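\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem*{clthm}{Classical Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\hp}{\mathbb{HP}}
\newcommand{\Riem}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}

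\title[Foliations of positive scalar curvature]{Existence of codimension one foliations with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Connes and Zhang, the index obstructions to positive scalar curvature also obstruct foliations whose leaves have positive scalar curvature. We prove a converse in codimension one. A closed $1$-connected manifold of dimension $n\geq 9$ has a smooth codimension one foliation with leafwise positive scalar curvature if and only if its Euler characteristic vanishes and it admits a metric of positive scalar curvature. In that case every hyperplane field is homotopic to such a foliation. For arbitrary fundamental groups we give a sufficient condition in terms of cobordism.

The proof uses Frenck's rigidity theorem for the Gromov--Lawson surgery map, which reduces the comparison of two metrics on a middle level set to a bordism computation. The other main step is a foliated surgery theorem for round handles.
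\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Metrics of positive scalar curvature (psc) and foliations of codimension one each obey a definitive existence theorem. The aim of this paper is to combine the two. We first recall them for simply connected manifolds.

\begin{clthm}
Let $M$ be a closed $1$-connected smooth manifold of dimension $n\geq 5$.
\begin{enumerate}
\item $M$ has a psc metric if and only if it is not spin, or is spin with $\alpha(M)=0\in KO_n$ (Lichnerowicz, Hitchin \cite{Hitchin}, Gromov--Lawson \cite{GL}, Stolz \cite{Stolz}).
\item $M$ has a smooth foliation of codimension one if and only if $\chi(M)=0$, and every hyperplane field is homotopic to a foliation (Thurston \cite{Thurston}).
\end{enumerate}
\end{clthm}

By a \emph{psc foliation} we mean a $C^\infty$ foliation $\mathcal F$, together with a smooth bundle metric on $T\mathcal F$ for which every leaf has positive scalar curvature. Connes \cite{Connes} proved that a closed oriented manifold carrying a psc foliation with $T\mathcal F$ spin has vanishing $\hat A$-genus. Zhang proved that a closed spin manifold carrying a psc foliation has vanishing $\alpha$-invariant, and drew the following conclusion \cite[Theorem 0.1 and Corollary 0.4]{Zhang}.

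\begin{thm}[Zhang]\label{thm:zhang}
A closed $1$-connected manifold of dimension at least $5$ which has a psc foliation has a psc metric.
\end{thm}

Subsequent work has found further obstructions and quantitative estimates; see for instance \cite{SuZhang}, \cite{Chen}, \cite{ChenSu}. The existence side of the problem asks whether the two obstructions in the Classical Theorem are the only ones. Fibre bundles and group actions supply examples, but we know of no general existence result. Neither of the classical proofs adapts directly. Thurston's construction gives no control over the geometry of the leaves, and a surgery in general destroys a foliation. Our main result settles the question in codimension one, except in a few low dimensions.

\begin{MainThm}\label{thm:A}
Let $M$ be a closed $1$-connected smooth manifold which has dimension $n\geq 9$, or is spin of dimension $8$. The following are equivalent.
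\begin{enumerate}
\item $M$ has a psc foliation of codimension one.
\item $\chi(M)=0$, and $M$ has a psc metric.
\end{enumerate}
If these conditions hold, every hyperplane field on $M$ is homotopic to the tangent field of a psc foliation.
\end{MainThm}

\begin{example}\label{ex:spheres}
A homotopy sphere of odd dimension $n\geq 7$ has a psc foliation of codimension one if and only if its $\alpha$-invariant vanishes (for $n=7$, see Remark \ref{rem:seven}). Some bound on the dimension is needed. A psc foliation of $S^3$ by surfaces would have compact leaves with finite fundamental group, which Reeb stability excludes.
\end{example}

We next allow arbitrary fundamental groups. A \emph{psc bundle} is a smooth bundle $F\to X\to Y$ of closed manifolds whose structure group is a compact Lie group acting on $F$ by isometries of a psc metric. For a fibration $\theta:B\to BO$, a \emph{$\theta$-structure} on $M$ is a lift $\ell:M\to B$ of the stable tangent bundle.

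\begin{MainThm}\label{thm:B}
Let $M$ be a closed connected orientable manifold of dimension $n\geq 8$ with $\chi(M)=0$, and let $\ell:M\to B$ be a $2$-connected $\theta$-structure. Assume that $[M]\in\Omega_n^\theta$ is represented by a disjoint union, possibly empty, of total spaces of psc bundles over bases of dimension at least $5$. Then $M$ has a psc foliation of codimension one.
\end{MainThm}

Many $1$-connected $4$-manifolds have no psc metric for gauge-theoretic reasons; the smooth quintic in $\cp^3$ is an example. Ebert \cite{Ebert} showed that such phenomena cancel after taking a product with another manifold. The same holds for foliations.

\begin{MainThm}\label{thm:C}
Let $M_0$ be a closed $1$-connected smooth $4$-manifold which is not spin or has signature zero. Let $Y$ be closed, connected and orientable, with $\dim Y\geq 5$ and $\chi(Y)=0$. Then $M_0\times Y$ has a psc foliation of codimension one.
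\end{MainThm}

We take our strategy from \cite{Ebert}. There, a rigidity theorem converts the question of whether two psc metrics are isotopic into one about the cobordism class of a mapping torus, and that class is controlled through a product structure. Here $M$ itself plays the role of the mapping torus, and twisted products with psc fibres play the role of the products.

We cut $M$ along a middle level $L$ into two handlebodies. The Gromov--Lawson construction produces a psc metric on $L$ from each side. By Frenck's rigidity theorem \cite{Frenck}, which we recall in \S\ref{sec:rigidity}, whether the two metrics are isotopic depends only on the cobordism class of $M$. In \S\ref{sec:bordism} we check that they are isotopic for psc bundles. This equips the level sets of a Morse function on $M$ with psc metrics.

It remains to remove the critical points. Following Asimov \cite{Asimov}, we pair them up into round handles. In \S\ref{sec:round} we show that a round handle carries a psc foliation which realizes the surgery map. The construction leaves a hole of the type filled by Thurston \cite{Thurston} and Meigniez \cite{Meigniez}. We arrange that the hole, and everything needed to fill it, lies in a region which is a product with a small round sphere. The geometry of the filling is then irrelevant. The pieces are assembled in \S\ref{sec:proofs}.

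Our results leave open the remaining cases with $5\leq n\leq 8$, and foliations of higher codimension.

\section{Rigidity theorem for the surgery map}\label{sec:rigidity}

\subsection{Frenck's theorem}

We write $\Riem^+(L)$ for the space of psc metrics on a compact manifold $L$ which are products near the boundary. Metrics in the same path component are \emph{isotopic}, and $g_{S^m}$ is the unit round metric. As in \cite[\S 2.3]{EF}, fix a smooth concave function $\tau:[0,\infty)\to[0,1]$ with $\tau(t)=\sin t$ near $0$ and $\tau(t)=1$ for $t\geq 2$. Put $\tau_\rho(t)=\rho\,\tau(t/\rho)$. The \emph{torpedo metric} of radius $\rho$ on a disc $D^k$ is $g^\rho_\tor=dr^2+\tau_\rho(r)^2g_{S^{k-1}}$, $r\leq 3\rho$. We use three facts, due to Gromov--Lawson, Gajer and Chernysh; see \cite[Theorems 1.1 and 1.2 and \S 2.2]{EF}.
\begin{enumerate}
\item[(S1)] Restriction $\Riem^+(L)\to\Riem^+(\partial L)$ is a Serre fibration.
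\item[(S2)] Let $Z\times D^k\subset L$ be a tube of codimension $0$, with $Z$ closed and $k\geq 3$. If $g_Z+g^\rho_\tor$ is psc, the subspace of metrics which have this form on the tube is weakly equivalent to $\Riem^+(L)$.
\item[(S3)] If a smooth path $g_t$ of psc metrics is traversed slowly enough, then $g_t+dt^2$ is psc.
\end{enumerate}

An $n$-dimensional cobordism $K:L_0\leadsto L_1$ is \emph{admissible} if it has a handle decomposition with all indices at most $n-3$. For $n\geq 7$, this is equivalent to $L_1\to K$ being $2$-connected. Consider a single handle of index $j\leq n-3$. By (S2), a psc metric on $L_0$ can be isotoped to equal $g_{S^{j-1}}+g^1_\tor$ on the attaching region. Replacing this piece by $g^1_\tor+g_{S^{n-j-1}}$ on $D^j\times S^{n-j-1}$ gives a psc metric on $L_1$. (A $0$-handle adds a round sphere.) Composing these operations gives the \emph{surgery map}
\[
\cS_K:\pi_0\Riem^+(L_0)\to\pi_0\Riem^+(L_1).
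\]

\begin{thm}[Frenck \cite{Frenck}]\label{thm:frenck}
Let $n\geq 7$.
\begin{enumerate}
\item $\cS_K$ does not depend on the admissible handle decomposition of $K$.
\item Let $K,K':L_0\leadsto L_1$ be admissible $\theta$-cobordisms which are $\theta$-cobordant relative to the boundary. If $L_1\to B$ is $2$-connected, then $\cS_K=\cS_{K'}$.
\end{enumerate}
\end{thm}

Part (1) builds on work of Walsh \cite{Walsh}. It implies that surgery maps are compatible with diffeomorphisms and with composition. For an admissible $U:\emptyset\leadsto L$, we write $g_U\in\pi_0\Riem^+(L)$ for the value of $\cS_U$ on the empty metric.

\subsection{Rotational metrics}

To compute surgery maps, we use metrics with spherical symmetry. That shrinking the orbits of a nonabelian group produces positive scalar curvature is an idea of Lawson and Yau \cite{LY}. We need a version which never decreases the scalar curvature.

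Let $Y$ be a compact manifold with corners whose boundary consists of two faces $\partial_0Y$ and $\partial_1Y$, meeting in their common boundary. Let $f\geq 0$ be a defining function for $\partial_0Y$, and let $E\to Y$ be a Euclidean vector bundle of rank $m+1\geq 3$. We call
\[
N=\{(y,v)\in E \;:\; |v|^2=f(y)\}
\]
a \emph{rotational manifold}. It is the sphere bundle of $E$, with the fibres over $\partial_0Y$ collapsed to points; these points form the \emph{axis}. Its boundary is the rotational manifold over $\partial_1Y$. Collars are always chosen compatibly with this structure.

\begin{defn}
A smooth metric on $N$ is \emph{rotational} if, away from the axis, it has the form
\[
g=\bar g+u^2g_{S^m}.
\]
Here $\bar g$ is a metric and $u$ a positive function on $Y\setminus\partial_0Y$, and the tangent bundle is split by a metric connection $\nabla$ on $E$. We write $\Riem^+_\rot(N)\subset\Riem^+(N)$ for the space of rotational psc metrics.
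\end{defn}

If $E$ is trivial, the rotational metrics with trivial connection are exactly the $O(m+1)$-invariant metrics. In general, smoothness along the axis does not depend on $\nabla$. Indeed, in a local trivialization with connection form $A$, the map $(\dot y,\dot v)\mapsto(\dot y,\dot v+A(\dot y)v)$ is a smooth automorphism of $TN$. It pulls back the metric built from the trivial connection to the one built from $\nabla$. Hence the triples $(\bar g,u^2,\nabla)$ which define rotational metrics form a nonempty convex set.

\begin{lem}\label{lem:shrink}
Let $g$ be a rotational metric. For $s\in[0,1]$ and $\rho>0$, let $g_{s,\rho}$ be obtained by replacing $u$ by $\phi(u)$, where $\phi(t)=(1-s)t+s\tau_\rho(t)$. Then $g_{s,\rho}$ is a smooth rotational metric, and for all sufficiently small $\rho$:
\begin{enumerate}
\item $\scal(g_{s,\rho})\geq\scal(g)$ for all $s$;
\item $\scal(g_{1,\rho})>0$.
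\end{enumerate}
The bound on $\rho$ can be chosen uniformly on compact families of metrics.
\end{lem}

\begin{proof}
We first examine the axis, using a local trivialization and the trivial connection. The submanifold $\{(y,re_1)\}\subset N$ is the double of $Y$, and $g$ restricts on it to a smooth extension of $\bar g$. The squared length $a$ of the tangent vector $e_2$ is a smooth positive function on the double, even in $r$, and $u=|r|\sqrt a$. So $u$ extends to a smooth odd function. By invariance, $|du|=1$ on the axis. The Laplacian $\Delta u=\operatorname{tr}\operatorname{Hess}u$ is odd as well, so there is a constant $C$ with $2m|\Delta u/u|\leq C$.

The function $\phi(u)^2-u^2$ is $|v|^4$ times a smooth function on $N$. The tensor $|v|^4g_{S^m}=|v|^2|dv|^2-\langle v,dv\rangle^2$ is smooth and vanishes on the axis. Thus $g_{s,\rho}$ is a smooth metric.

By O'Neill's formula \cite[9.37]{Besse},
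\[
\scal(g)=\scal(\bar g)+m(m-1)\frac{1-|du|^2}{u^2}-2m\frac{\Delta u}{u}-u^2Q,
\]
where $Q\geq 0$ comes from the curvature of $\nabla$ and does not involve $u$. Put $p=u\phi'(u)/\phi(u)$. Concavity gives $0\leq p\leq 1$ and $\phi\leq u$. The difference $\scal(g_{s,\rho})-\scal(g)$ equals
\[
m(m-1)\Bigl(\frac1{\phi^2}-\frac1{u^2}+(1-p^2)\frac{|du|^2}{u^2}\Bigr)+2m(1-p)\frac{\Delta u}{u}-2m\frac{\phi''}{\phi}|du|^2+(u^2-\phi^2)Q .
\]
The last two terms are nonnegative and $m\geq 2$. Therefore
\begin{equation}\label{eq:estimate}
\scal(g_{s,\rho})-\scal(g)\geq 2\Bigl(\frac1{\phi^2}-\frac1{u^2}\Bigr)+(1-p)\Bigl(\frac{2|du|^2}{u^2}-C\Bigr).
\end{equation}

Choose $u_0>0$ such that $Cu_0^2\leq 1$ and $|du|^2\geq\frac12$ on $\{u\leq u_0\}$. On this set both terms in \eqref{eq:estimate} are nonnegative. Where $u\geq u_0$, and for $2\rho\leq u_0$, we have $\phi=(1-s)u+s\rho$. Hence
\[
1-p=\frac{s\rho}{\phi},\qquad \frac1{\phi^2}-\frac1{u^2}\geq\frac{2(u-\phi)}{\phi u^2}=\frac{2s(u-\rho)}{\phi u^2}\geq\frac{s}{\phi u}.
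\]
The right hand side of \eqref{eq:estimate} is then at least $\frac s\phi(\frac2u-C\rho)$, which is nonnegative for small $\rho$. This proves (1).

The function $\tau(t)^{-2}-t^{-2}$ is positive on $(0,\infty)$, with limits $\frac13$ and $1$ at the ends. So it is bounded below by some $c>0$. For $s=1$, \eqref{eq:estimate} gives
\begin{equation}\label{eq:large}
\scal(g_{1,\rho})\geq\scal(g)+2c\rho^{-2}-C,
\end{equation}
which proves (2). All constants can be chosen uniformly on compact families.
\end{proof}

\begin{lem}\label{lem:rot}
Let $N$ be a rotational manifold.
\begin{enumerate}
\item $\Riem^+_\rot(N)$ is weakly contractible.
\item Each element of $\Riem^+_\rot(\partial N)$ extends to an element of $\Riem^+_\rot(N)$.
\item Two elements of $\Riem^+_\rot(N)$ with the same boundary value are isotopic in $\Riem^+(N)$ relative to the boundary.
\end{enumerate}
\end{lem}

\begin{proof}
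(1) A map from a sphere to $\Riem^+_\rot(N)$ extends over the disc in the convex set of all rotational metrics which are products near $\partial N$. Apply Lemma \ref{lem:shrink} to this compact family. At $s=1$ the whole disc consists of psc metrics, and the boundary sphere consists of psc metrics for all $s$.

(2) Take any element of $\Riem^+_\rot(N)$. By (1), its boundary value is joined to the given one by a path in $\Riem^+_\rot(\partial N)$. Attach the corresponding cylinder from (S3), which is rotational.

(3) Join the two metrics by a path in $\Riem^+_\rot(N)$. The boundary values form a loop, which is nullhomotopic by (1) applied to $\partial N$. Now use (S1).
\end{proof}

\subsection{Rotational cobordisms}

\begin{construction}\label{con:rot}
Let $L_0$ be a closed $(n-1)$-manifold. Let $Z:Z_-\leadsto Z_+$ be a cobordism of dimension $n-k$, with $k\geq 3$, and let $E\to Z$ be a Euclidean bundle of rank $k$. Suppose that the disc bundle $D(E|_{Z_-})$ is embedded in $L_0$, and let $L^\circ$ be the complement of its interior. Choose $h:Z\to[0,3]$ with $h^{-1}(0)=Z_-$, $h^{-1}(3)=Z_+$, and all critical values in $(1,2)$. Put
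\[
R=\{(z,t,v)\;:\;z\in Z,\ t\in[1,2],\ v\in E_z,\ |v|^2=t-h(z)\},
\]
and let $N_t\subset R$ be the slice at height $t$. For regular values $t$, this is a rotational manifold over $\{h\leq t\}$, with boundary $\partial L^\circ$. Moreover $N_1\cong D(E|_{Z_-})$. We obtain a \emph{rotational cobordism}
\[
K=(L^\circ\times[1,2])\cup R\;:\;L_0=L^\circ\cup N_1\leadsto L_1=L^\circ\cup N_2 .
\]
Up to diffeomorphism, $K$ is the result of attaching $D(E)$ to $L_0\times[0,1]$ along $D(E|_{Z_-})$. Neither $K$ nor the rotational structures of its ends depend on $h$. The case where $L_0=\emptyset$ and $Z$ is closed gives $K=D(E)$.
\end{construction}

\begin{prop}\label{prop:compare}
Let $n\geq 7$ and let $K$ be a rotational cobordism. Then $K$ is admissible. If $g_0\in\Riem^+(L_0)$ and $g_1\in\Riem^+(L_1)$ agree on $L^\circ$ and restrict to elements of $\Riem^+_\rot(N_1)$ and $\Riem^+_\rot(N_2)$, then $\cS_K[g_0]=[g_1]$.
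\end{prop}

\begin{proof}
Take $h$ to be a Morse function with distinct critical values. Then $t=h(z)+|v|^2$ is a Morse function on $K$. Its critical points are those of $h$, with the same indices, and these are at most $n-k\leq n-3$. By Lemma \ref{lem:rot}(2), the metric $g_0|_{L^\circ}$ extends by a rotational psc metric over each regular slice. So we may assume that there is a single critical point, of index $j$.

Choose a Morse chart for $h$ and a trivialization of $E$ over it. Choose a gradient-like vector field for $t$ which is standard in this chart, is tangent to $\partial L^\circ\times[1,2]$, and whose flow respects the rotational structure. This yields decompositions into rotational manifolds
\[
N_1=N'\cup(S^{j-1}\times D^{n-j}),\qquad N_2=N'\cup(D^j\times S^{n-j-1}),
\]
where $O(k)$ acts on the last $k$ coordinates of $\bR^{n-j}$. The standard metrics on the two surgery pieces are $O(k)$-invariant, hence rotational. By Lemma \ref{lem:rot}(2), there is a rotational psc metric on $N'$ which matches $g_0$ on $\partial L^\circ$ and the standard metric on $S^{j-1}\times S^{n-j-1}$.

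Gluing gives metrics $g_0'$ and $g_1'$ on $L_0$ and $L_1$, and $\cS_K[g_0']=[g_1']$ by the definition of $\cS_K$. By Lemma \ref{lem:rot}(3), $g_0'$ is isotopic to $g_0$ and $g_1'$ to $g_1$.
\end{proof}

\section{The bordism computation}\label{sec:bordism}

In this section $n\geq 7$.

\begin{defn}
An \emph{admissible splitting} of a closed $n$-manifold is a decomposition $M=U\cup_LW$ in which $U$ and $W$ are admissible cobordisms $\emptyset\leadsto L$. The splitting is \emph{balanced} if $g_U=g_W$ in $\pi_0\Riem^+(L)$. A manifold is \emph{balanced} if it has a balanced splitting.
\end{defn}

Disjoint unions of balanced manifolds are balanced, and so is the empty manifold.

\begin{prop}\label{prop:invariance}
Let $M$ have a $2$-connected $\theta$-structure and be $\theta$-cobordant to a balanced manifold. Then every admissible splitting of $M$ is balanced.
\end{prop}

\begin{proof}
Let $M=U\cup_LW$ be admissible. Then $L\to M$ is $2$-connected, and hence so is $L\to B$. Let $X=X_-\cup_{L'}X_+$ be a balanced splitting of a representative of $[M]$. The $\theta$-cobordism classes of nullbordisms of a given manifold form a torsor under $\Omega^\theta_n$. Reading $W$ and $X_+$ backwards, we have
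\[
[U]-[W]=[M]=[X]=[X_-]-[X_+].
\]
Choose a $\theta$-cobordism $V:L'\leadsto L$ with $[X_-\cup V]=[U]$, for instance the disjoint union of $U$ and the reverse of $X_-$. Then also $[X_+\cup V]=[W]$. Since $L\to B$ is $2$-connected, we can make $V$ admissible by $\theta$-surgeries in its interior; this is the standard step in the proof of \cite[Theorem 1.5]{EF}. By Theorem \ref{thm:frenck},
\[
g_U=\cS_V(g_{X_-})=\cS_V(g_{X_+})=g_W.\qedhere
\]
\end{proof}

Let $F\to X\to Y$ be a psc bundle, with fibre metric $g_F$. A metric $g_Y$, a principal connection and a number $\epsilon>0$ determine a metric $g_Y+\epsilon g_F$ on $X$. By O'Neill's formula, its scalar curvature increases to infinity as $\epsilon$ decreases to $0$. We call the psc metrics of this form \emph{collapsed}. The choices of $g_Y$ and of the connection form a convex set, so all collapsed metrics on $X$ are isotopic.

\begin{prop}\label{prop:bundles}
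The total space $X^n$ of a psc bundle is balanced in each of the following cases.
\begin{enumerate}
\item The base has dimension $e\geq 5$.
\item The fibre is $\hp^2$ and the structure group is $PSp(3)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Write the base as $Y_-\cup Y_+$, where $Y_-$ is the union of the handles of index at most $2$. Both halves are handlebodies with indices at most $e-3$. It is enough to show the following: if $Y'$ is such a handlebody and $X'\to Y'$ is a psc bundle, then $X'$ is admissible and $g_{X'}$ is the class of the collapsed metrics on $\partial X'$.

We argue by induction on the handles. The bundle is trivial over a handle $D^j\times D^k$, where $k=e-j\geq 3$. Attaching $F\times D^j\times D^k$ is therefore a rotational cobordism with $Z=F\times D^j$. On the base, choose metrics before and after the surgery which agree outside the surgery pieces and are standard on them. Choose connections which agree outside the surgery pieces and are trivial on them. For small $\epsilon$, the two collapsed metrics satisfy the hypothesis of Proposition \ref{prop:compare}. This completes the induction.

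(2) By (1) we may assume that the base has dimension at most $4$. Since $\hp^2$ is $3$-connected, the bundle has a section. So the structure group reduces to $H=P(Sp(2)\times Sp(1))$. There is an $H$-equivariant decomposition $\hp^2=D^8\cup_{S^7}D(\nu)$, where $\nu$ is the normal bundle of $\hp^1$. It splits $X$ into two disc bundles over closed manifolds, of ranks $8$ and $4$. Their common boundary is a bundle of $7$-spheres.

Take a collapsed metric on this boundary whose fibres are round $7$-spheres. It is rotational for the bundle of rank $8$. The round metric on $S^7$ is a connection metric for the Hopf bundle $S(\nu)\to\hp^1$, with round fibres and an $H$-invariant connection. So the same metric is also rotational for the bundle of rank $4$. Proposition \ref{prop:compare}, applied to each side, shows that the splitting is balanced.
\end{proof}

Splittings of $\hp^2$-bundles as in (2) were used by Ebert and Wiemeler \cite{EW} to study the homotopy type of spaces of psc metrics.

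\begin{prop}\label{prop:simplyconnected}
Let $M$ be a closed $1$-connected psc manifold which has dimension $n\geq 9$, or is spin of dimension $n\geq 7$. Then every admissible splitting of $M$ is balanced.
\end{prop}

\begin{proof}
Take $B=B\Spin$ if $M$ is spin and $B=B\SO$ otherwise. In both cases $M\to B$ is $2$-connected. In the spin case $\alpha(M)=0$. Every class in the kernel of $\alpha:\Omega_n^\Spin\to KO_n$ is represented by an $\hp^2$-bundle with structure group $PSp(3)$, by Stolz \cite{Stolz} at the prime $2$ and Kreck--Stolz \cite{KS} at odd primes. Every class in $\Omega^\SO_n$, $n>0$, is represented by a $\cp^2$-bundle with structure group $PU(3)\rtimes\bZ/2$ \cite[Theorem 1.1]{Fuehring}. For $n\geq 9$ its base has dimension at least $5$. Apply Propositions \ref{prop:bundles} and \ref{prop:invariance}.
\end{proof}

\section{Foliating a round handle}\label{sec:round}

From now on, foliations have codimension one. On a cobordism $K:L_0\leadsto L_1$ we require a psc foliation to be a product near the boundary: the leaves there are parallel copies of $L_0$ or $L_1$, with a constant metric $g_0$ or $g_1$. We then say that the foliation runs \emph{from $[g_0]$ to $[g_1]$}.

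An isotopy of psc metrics on $L$ is a psc foliation of $L\times[0,1]$ by level sets. Hence psc foliations can be glued whenever their boundary metrics are isotopic. They can also be read backwards.

A \emph{round $i$-handle} is $S^1\times D^i\times D^{n-1-i}$, attached along $S^1\times S^{i-1}\times D^{n-1-i}$. A \emph{neck} in a connected orientable manifold is a closed connected two-sided hypersurface with connected complement. The result of this section is a foliated surgery theorem.

\begin{prop}\label{prop:round}
Let $n\geq 7$.
\begin{enumerate}
\item The round $0$-handle $U=S^1\times D^{n-1}$ has a psc foliation with boundary metric $g_U$.
\item Let $L_0$ be closed, connected and orientable. Let $K:L_0\leadsto L_1$ be given by attaching a round $i$-handle, $1\leq i\leq n-5$, in the complement of a neck. Then for each $g_0\in\Riem^+(L_0)$, there is a psc foliation on $K$ from $[g_0]$ to $\cS_K[g_0]$.
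\end{enumerate}
\end{prop}

Some hypothesis like the neck is unavoidable: if $L_0$ were $1$-connected, Reeb stability would force $K$ to be a product.

\subsection{Holes}

Let $J$ be a compact interval with coordinate $t$, and let $\Sigma=S^a\times S^b$ with $a\geq 1$ and $b\geq 0$. Suppose that a manifold of dimension $a+b+3$ contains $\Sigma\times D^2\times J$, and that the complement carries a cooriented foliation with two properties:
\begin{itemize}
\item near the \emph{floor} and the \emph{ceiling} $\Sigma\times D^2\times\partial J$, it is given by $dt$;
\item along $\Sigma\times\partial D^2\times J$, it is pulled back from the suspension over $\partial D^2$ of a diffeomorphism with compact support in the interior of $J$, called the \emph{monodromy}.
\end{itemize}
We call $\Sigma\times D^2\times J$ a \emph{hole}. A \emph{gallery} for a component of the hole is a thin tube around an embedded arc in the complement of the hole, transverse to the foliation, which runs from the ceiling of that component to its floor.

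\begin{thm}[Thurston \cite{Thurston}; Meigniez {\cite[Proposition 2.5]{Meigniez}}]\label{thm:holes}
Assume that the monodromy is a commutator of compactly supported diffeomorphisms, and that the components of the hole have disjoint galleries. Then the foliation on the complement of the hole and the galleries extends to a smooth foliation of the whole manifold.
\end{thm}

The theorem holds for any monodromy, but the case of a commutator is the one written out in \cite{Meigniez}, and it suffices here.

\subsection{Rotational foliations}

Let $R\subset Z\times[1,2]\times\bR^k$ be as in Construction \ref{con:rot}, with $E$ trivial.

\begin{lem}\label{lem:leafwise}
Let $\cG$ be a foliation of $Z\times[1,2]$ which is transverse to the graph $\{t=h(z)\}$. Then $\cG$ pulls back to an $O(k)$-invariant foliation of $R$. Any $O(k)$-invariant leafwise metric on $R$ becomes psc when the radius $u$ of the orbits is replaced by $\tau_\rho(u)$, for all sufficiently small $\rho$.
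\end{lem}

\begin{proof}
Use $(z,v)$ as coordinates on $R$. If $\cG$ is locally given by a submersion $\Phi$, its pullback is given by $\Phi(z,h(z)+|v|^2)$. Where $v\neq 0$, this is a submersion because $R\to Z\times[1,2]$ is. Where $v=0$, its derivative in the $z$-direction is nonzero by transversality. So the leaves are invariant and transverse to $\{v=0\}$, and they are locally rotational manifolds.

The proof of Lemma \ref{lem:shrink} now applies leafwise. The new metric is smooth on $R$ by the same formula. The estimate \eqref{eq:large} is pointwise, and the leafwise quantities $\scal(g)$ and $\Delta u/u$ are bounded because $R$ is compact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:round}(1)]
Take $Z=\bR/\bZ$ with coordinate $\zeta$, and $h=\frac32$, $k=n-1$. Then $R=S^1\times D^{n-1}$. Let $\lambda$ be a function with compact support in $(1,2)$ and $\lambda(\frac32)\neq 0$. Let $\cG$ be defined by
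\begin{equation}\label{eq:reeb}
dt+\lambda(t)\,d\zeta .
\end{equation}
It is transverse to the graph of $h$. Apply Lemma \ref{lem:leafwise} to an invariant leafwise metric which is constant in a collar. The boundary metric is rotational, so its class is $g_U$ by Proposition \ref{prop:compare}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:round}(2)}

Put $T=S^1\times S^{i-1}$ and $k=n-2-i\geq 3$. The attaching region is $T\times D^{k+1}\subset L_0$, and it misses a neck $S$. Let $\zeta\in\bR/\bZ$ be the first coordinate of $T$.

\medskip\noindent
\emph{Step 1: a framed submanifold which runs through the neck.}
Start with $T\times D^2$, where $D^2$ is a flat disc in the interior of $D^{k+1}$, and fix a closed arc $D^1\subset\partial D^2$. Attach thin $1$-handles to $T\times D^2$ inside $L_0$. The first follows an arc which crosses $S$ once, transversely. If $i=1$, a second one joins the two components and misses $S$. Place the feet at $\zeta=\frac12$, away from $T\times D^1$. Choose the orientations of the handles so that the normal framing of $T\times D^2$ extends over them.

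The boundary of the result is a closed connected $(i+1)$-manifold $Z_-$ with a tubular neighbourhood $Z_-\times D^k\subset L_0$. It is obtained from $T\times S^1$ by adding one or two tubes. The embedding $T\times D^1\times D^k\subset L_0$ is isotopic to the attaching map. So $K$ is the rotational cobordism associated with the trivial bundle over
\[
Z=(Z_-\times[0,1])\cup_{T\times D^1}(S^1\times D^i\times D^1).
\]
Choose $h$ on $Z$ with a single circle of critical points, near which $h=\frac32-|x|^2+y^2$ in coordinates $(\zeta,x,y)\in S^1\times D^i\times D^1$. Choose a gradient-like vector field $\xi$ for $h$ which has no $\zeta$-component over $T\times D^1$ and on the handle. Its flow identifies $\{h\leq 1\}$ with $Z_-\times[0,1]$.

\medskip\noindent
\emph{Step 2: two circle-valued functions.}
Modify $\zeta$ near the feet and extend it to a map $\zeta:Z_-\to\bR/\bZ$ which equals $\frac12$ on the tubes. Then $0$ is a regular value, with preimage $\Sigma=S^{i-1}\times S^1$.

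Let $\sigma:L_0\to\bR/\bZ$ wind once around the circle across a thin bicollar of $S$, and be $0$ elsewhere. We can arrange that $\sigma$ is constant on the normal discs of a slight enlargement of $Z_-\times D^k$. On $Z_-$, the form $d\sigma$ is supported inside the first tube, where $\zeta$ is constant.

Extend $\zeta$ and $\sigma$ to $Z$ so that they are constant along $\xi$. On the round handle, $\zeta$ is the first coordinate and $\sigma=0$.

\medskip\noindent
\emph{Step 3: a foliation with a hole.}
Remove from the annulus $\bR/\bZ\times[0,1]$ a small open disc centred at $(0,\frac12)$, and let $D^2$ now denote its closure. On the complement, choose a closed $1$-form $\beta_0$ which vanishes near $\bR/\bZ\times 0$ and equals $d\zeta$ near $\bR/\bZ\times 1$. Its period along $\partial D^2$ is $\pm1$. After subtracting a form pulled back from $[0,1]$, we may assume that $\beta_0$ restricts to zero on the segment $\{\frac12\}\times[0,1]$.

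The preimage of $D^2$ under $(\zeta,h):\{h\leq 1\}\to\bR/\bZ\times[0,1]$ is $\Sigma\times D^2$. On its complement in $Z$, define a closed $1$-form by
\[
\beta=(\zeta,h)^*\beta_0\ \text{ where } h\leq 1,\qquad \beta=d\zeta\ \text{ where } h\geq 1 .
\]
It vanishes near $Z_-$, and near the support of $d\sigma$.

Let $J=[t_-,t_+]\subset(1,2)$ contain $\frac32$ in its interior. Choose a vector field $\eta$ and a diffeomorphism $\gamma$, both with compact support in the interior of $J$, such that $\eta(\frac32)\neq 0$ and $\gamma_*\eta$ has support disjoint from that of $\eta$. Define $\lambda$ by $\lambda\partial_t=\eta-\gamma_*\eta$. The time-one map of $\lambda\partial_t$ is a commutator. Next fix $t'_+\in(t_+,2)$. Choose a function $\mu$ with compact support in $(1,2)$ such that the time-one map of $-\mu\partial_t$ takes $t'_+$ to a point $t'_-<t_-$.

On the complement of $\Sigma\times D^2\times J$ in $Z\times[1,2]$, consider the form
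\begin{equation}\label{eq:form}
\omega=dt+\lambda(t)\,\beta+\mu(t)\,d\sigma ,
\end{equation}
where the middle term is read as zero for $t\notin J$. It vanishes nowhere. Near each point at most one of the last two terms is present, and $\beta$ and $d\sigma$ are closed. So $\omega$ is integrable. The set $\Sigma\times D^2\times J$ is a hole whose monodromy is a commutator.

The graph of $h$ lies over $\{h\geq 1\}$. There $\omega$ restricts to $dh+\lambda(h)d\zeta+\mu(h)d\sigma$. Away from the critical circle this form is positive on $\xi$. On the critical circle it equals $\lambda(\frac32)d\zeta\neq 0$. So the foliation is transverse to the graph.

\medskip\noindent
\emph{Step 4: filling the hole.}
We find a gallery inside $\{0<h<1\}\times(1,2)$. Start on the ceiling of a component of the hole and rise vertically to height $t'_+$. Since $Z_-$ is connected, there is a loop in $Z_-\times\{\frac12\}$, based under the starting point, which crosses the support of $d\sigma$ once in the positive direction. Follow its lift to the leaf.

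Before the crossing, the lift stays at height $t'_+$, where $\lambda=0$. During the crossing $\beta=0$, so the lift ends the crossing at height $t'_-$. It then stays at that height. In particular it misses the hole. Finally, rise vertically to the floor.

Tilt the leafwise part of this path slightly upwards, so that the whole path is transverse to the foliation. The ambient dimension is $i+3\geq 4$, so a small perturbation makes it embedded. If $i=1$, do the same for the other component, and make the two arcs disjoint.

Theorem \ref{thm:holes} now gives a foliation $\cG$ of $Z\times[1,2]$. It agrees with \eqref{eq:form} outside a compact subset of $\{0<h<1\}\times(1,2)$. Thus $\cG$ is transverse to the graph of $h$, is given by $dt$ near $t=1$ and $t=2$, and is given by $dt+\mu(t)d\sigma$ near $Z_-\times[1,2]$.

\medskip\noindent
\emph{Step 5: the metric.}
Pull $\cG$ back to $R$, and foliate $L^\circ\times[1,2]$ by $dt+\mu(t)d\sigma$. These fit together to a foliation of $K$ which is a product near the boundary. On $L^\circ\times[1,2]$, and near it, the leaves project to $L_0$ by local diffeomorphisms.

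Fix a metric $g_{Z_-}$. By a partition of unity and averaging, choose an $O(k)$-invariant leafwise metric on $R$ with two properties. It is constant in invariant collars of $N_1$ and $N_2$. Near $\partial L^\circ\times[1,2]$, it is pulled back from the product metric $ds^2+g_{Z_-}+g_{S^{k-1}}$ on a collar of $\partial L^\circ=Z_-\times S^{k-1}$.

Shrink the orbits as in Lemma \ref{lem:leafwise}. Take $\rho\leq\frac12$ so small that the result is psc, and that $g_{Z_-}+g^\rho_\tor$ is psc. Near $\partial L^\circ\times[1,2]$, the new metric is pulled back from $ds^2+g_{Z_-}+\rho^2g_{S^{k-1}}$.

By (S2), we may isotope $g_0$ so that it equals $g_{Z_-}+g^\rho_\tor$ on $Z_-\times D^k$ and is a product near $\partial L^\circ$. Pull $g_0|_{L^\circ}$ back to the leaves in $L^\circ\times[1,2]$. This matches the metric on $R$, so we have a psc foliation of $K$.

Its two boundary metrics agree with $g_0$ on $L^\circ$, and they are rotational on $N_1$ and $N_2$. The first is isotopic to $g_0$ by Lemma \ref{lem:rot}(3). The second then represents $\cS_K[g_0]$ by Proposition \ref{prop:compare}. \qed

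\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Round handle decompositions}

We use Asimov's fundamental lemma on round handles \cite{Asimov}. It says that attaching an $i$-handle and an $(i+1)$-handle along disjoint regions of a connected boundary, with $1\leq i\leq n-2$, is the same as attaching a round $i$-handle. The round handle is attached along the connected sum of the second attaching sphere with a thin $S^1\times S^{i-1}$ around the first. So if both handles miss a neck, the round handle can be chosen to miss it too.

Put $T_j=S^j\times D^{n-j}$. A trivial $j$-handle adds a boundary connected summand $T_j$, and a $(j+1)$-handle removes it again.

\begin{lem}\label{lem:handlebody}
Let $n\geq 7$. Let $U$ be an orientable $n$-dimensional handlebody with one $0$-handle, all indices at most $n-4$, and $\chi(U)=0$. Then $U'=U\natural T_1\natural T_2$ has a psc foliation with boundary metric $g_{U'}$.
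\end{lem}

\begin{proof}
We build $U'$ from a round $0$-handle, which we view as the boundary connected sum of the $0$-handle of $U$ with $T_1$. All later handles will miss the neck $*\times S^{n-2}\subset\partial T_1$. They will come in disjoint pairs with indices $(i,i+1)$, where $1\leq i\leq n-5$, and all intermediate boundaries will be connected and orientable. Asimov's lemma, Proposition \ref{prop:round} and Theorem \ref{thm:frenck}(1) then give the result.

Attach the remaining handles of $U$ one at a time. Pair each handle of index $i\geq 2$ with a trivial $(i-1)$-handle, and each $1$-handle with a trivial $2$-handle. The outcome is $U\natural T_1$ with $a_j$ further summands $T_j$, for $1\leq j\leq n-5$. Each pair preserves the Euler characteristic, so $0=\chi(U)-1+\sum_j(-1)^ja_j$. Thus $a=(a_j)$ has the same alternating sum as the unit vector $e_2$, and
\[
a-e_2=\sum_{j=1}^{n-6}b_j(e_j+e_{j+1})
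\]
for some integers $b_j$. For each $j$ with $b_j<0$, add $T_j\natural T_{j+1}$ exactly $|b_j|$ times, using pairs of indices $(j,j+1)$. Afterwards, for each $j$ with $b_j>0$, remove $T_j\natural T_{j+1}$ exactly $b_j$ times, using pairs of indices $(j+1,j+2)$. What remains is $U\natural T_1\natural T_2$.
\end{proof}

\begin{prop}\label{prop:assemble}
Let $n\geq 7$, and let $M=U\cup_LW$ be a balanced splitting in which $U$ and $W$ satisfy the hypotheses of Lemma \ref{lem:handlebody}. Then $M$ has a psc foliation which is given by \eqref{eq:reeb} on one of its round $0$-handles.
\end{prop}

\begin{proof}
We cannot use $L$ as a leaf, since it need not have a neck. Choose disjoint discs $D_1,D_2\subset L$. For $a=1,2$, let $V_a:L\leadsto L_a$ attach a trivial $1$-handle and a trivial $2$-handle in $D_a$. Let $C_a:L_a\leadsto L$ attach the disjoint $2$-handle and $3$-handle which cancel them. Put $U'=U\cup V_1$ and $W'=W\cup V_2$. Then
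\[
M\cong U'\cup_{L_1}C_1\cup_LC_2\cup_{L_2}W',
\]
where the last two pieces are read backwards.

Let $V_{12}:L\leadsto L_{12}$ attach all four trivial handles. Let $C_1':L_{12}\leadsto L_2$ and $C_2':L_{12}\leadsto L_1$ attach the cancelling handles over $D_1$ and $D_2$ respectively. Since the discs are disjoint, we can exchange the order of the two middle pieces:
\[
M\cong U'\cup_{L_1}C_2'\cup_{L_{12}}C_1'\cup_{L_2}W',
\]
where now $C_2'$ and $W'$ are read backwards. Moreover $V_{12}\cup C_2'\cong V_1$ and $V_{12}\cup C_1'\cong V_2$ relative to the boundary.

Put $g=g_U=g_W$ and $g_{12}=\cS_{V_{12}}(g)$. By Theorem \ref{thm:frenck}(1),
\[
\cS_{C_2'}(g_{12})=\cS_{V_1}(g)=g_{U'},\qquad \cS_{C_1'}(g_{12})=\cS_{V_2}(g)=g_{W'}.
\]
Each $C_a'$ is given by a round $2$-handle which misses the neck created in the other disc. By Proposition \ref{prop:round}(2), $C_2'$ has a psc foliation from $g_{12}$ to $g_{U'}$, and $C_1'$ has one from $g_{12}$ to $g_{W'}$. Lemma \ref{lem:handlebody} provides psc foliations of $U'$ and $W'$ with these boundary metrics. Glue the four pieces.
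\end{proof}

\begin{lem}\label{lem:split}
A closed connected orientable manifold of dimension $n\geq 8$ with $\chi(M)=0$ has a splitting $M=U\cup_LW$ in which $U$ and $W$ satisfy the hypotheses of Lemma \ref{lem:handlebody}.
\end{lem}

\begin{proof}
Take a handle decomposition with one $0$-handle and one $n$-handle, and let $U$ be the union of the handles of index at most $3$. The complement $W$ has dual handles of index at most $n-4$.

For $j\in\{3,4\}$, we can introduce a cancelling pair of indices $(j,j+1)$ in a collar of $\partial U$ and give the $j$-handle to $U$. This changes $\chi(U)$ by $(-1)^j$. The new handles of $U$ and $W$ have indices $j$ and $n-j-1$, both between $3$ and $n-4$. So we can achieve $\chi(U)=0$.

Then $\chi(L)=0$, because $L$ is odd-dimensional for even $n$, and $\chi(L)=2\chi(U)$ for odd $n$. Hence $\chi(W)=\chi(M)-\chi(U)+\chi(L)=0$.
\end{proof}

\subsection{Conclusion of the argument}

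\begin{proof}[Proof of Theorem \ref{thm:B}]
The splitting from Lemma \ref{lem:split} is admissible. It is balanced by Propositions \ref{prop:bundles}(1) and \ref{prop:invariance}. Apply Proposition \ref{prop:assemble}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use the product structure from \cite[\S 3]{Ebert}. Let $B_0=B\Spin$ if $M_0$ is spin, and $B_0=B\SO$ otherwise. Then $M_0$ is $B_0$-cobordant to a manifold $M_1$ which is empty or a disjoint union of copies of $\pm\cp^2$. Let $\theta:B_0\times Y\to BO$ classify the sum of the universal bundle and $TY$. The evident $\theta$-structure on $M_0\times Y$ is $2$-connected. This manifold is $\theta$-cobordant to $M_1\times Y$, which is a union of psc bundles over $Y$. Since $\chi(M_0\times Y)=0$, Theorem \ref{thm:B} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If (1) holds, then $M$ has a line field, so $\chi(M)=0$. It has a psc metric by Theorem \ref{thm:zhang}. If (2) holds, the splitting from Lemma \ref{lem:split} is balanced by Proposition \ref{prop:simplyconnected}, and Proposition \ref{prop:assemble} gives (1).

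For the last claim, note that a hyperplane field on $M$ is the kernel of a nowhere vanishing $1$-form, because $M$ is $1$-connected. The obstructions to a homotopy between two such forms lie in
\[
H^{n-1}(M;\pi_{n-1}S^{n-1})=0\quad\text{and}\quad H^n(M;\pi_nS^{n-1})=\bZ/2 .
\]
So there are at most two homotopy classes. We show that two different classes are realized.

On the round $0$-handle $S^1\times D^{n-1}$ from Proposition \ref{prop:assemble}, consider the forms
\[
\omega_s=d|v|^2+s\,\lambda\bigl(\tfrac32+|v|^2\bigr)\,d\zeta,\qquad s\in[-1,1].
\]
They agree near the boundary. Extend them over $M$ by a fixed defining form of our foliation. Both $\omega_1$ and $\omega_{-1}$ define psc foliations, since the sign of $\lambda$ played no role in the construction.

The zero set of a generic path of $1$-forms between two nowhere vanishing forms is a closed $1$-manifold $\Gamma\subset M\times[-1,1]$. The derivative of the path identifies its normal bundle with $T^*M\cong TM$, which gives $\Gamma$ a stable framing. The resulting class in $\pi_1^{\mathrm{st}}=\bZ/2$ does not depend on the path, because the space of $1$-forms is convex. In particular it vanishes if the two forms are homotopic through nowhere vanishing forms.

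The path $\omega_s$ vanishes, transversely, exactly on the circle $\{v=0,\ s=0\}$. All data near this circle are invariant under translation in $\zeta$. So the framing is the Lie framing, which is nonzero in $\pi_1^{\mathrm{st}}$. Hence $\omega_1$ and $\omega_{-1}$ are not homotopic.
\end{proof}

\begin{rem}\label{rem:seven}
A homotopy $7$-sphere is a union of two discs. Introducing a cancelling pair of indices $(3,4)$ splits it into two copies of $S^3\times D^4$, which satisfy the hypotheses of Lemma \ref{lem:handlebody}. Since $\Omega_7^\Spin=0$, the splitting is balanced by Proposition \ref{prop:invariance}. Proposition \ref{prop:assemble} then gives the case $n=7$ of Example \ref{ex:spheres}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Asimov} D. Asimov, \emph{Round handles and non-singular Morse--Smale flows}, Ann. of Math. (2) \textbf{102} (1975), 41--54.

\bibitem{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

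\bibitem{Chen} H. Chen, \emph{Positive scalar curvature on foliations: leafwise band width}, arXiv:2609.24786.

\bibitem{ChenSu} H. Chen and G. Su, \emph{Positive scalar curvature on foliations: long neck problem}, arXiv:2610.10344.

\bibitem{Connes} A. Connes, \emph{Cyclic cohomology and the transverse fundamental class of a foliation}, Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser. 123, 1986, 52--144.

\bibitem{Ebert} J. Ebert, \emph{Cancellation properties for exotic $4$-dimensional positive scalar curvature metrics}, arXiv preprint, May 2025.

\bibitem{EF} J. Ebert and G. Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex. \textbf{27} (2021); arXiv:1807.06311.

\bibitem{EW} J. Ebert and M. Wiemeler, \emph{On the homotopy type of the space of metrics of positive scalar curvature}, J. Eur. Math. Soc. \textbf{26} (2024).

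\bibitem{Frenck} G. Frenck, \emph{The action of the mapping class group on metrics of positive scalar curvature}, Math. Ann. \textbf{382} (2022), 1143--1180; arXiv:1912.08613.

\bibitem{Fuehring} S. F\"uhring, \emph{Bordism and projective space bundles}, arXiv:2006.15394.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. (2) \textbf{111} (1980), 423--434.

\bibitem{Hitchin} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem{KS} M. Kreck and S. Stolz, \emph{$\hp^2$-bundles and elliptic homology}, Acta Math. \textbf{171} (1993), 231--261.

\bibitem{LY} H. B. Lawson and S.-T. Yau, \emph{Scalar curvature, non-abelian group actions, and the degree of symmetry of exotic spheres}, Comment. Math. Helv. \textbf{49} (1974), 232--244.

\bibitem{Meigniez} G. Meigniez, \emph{Regularization and minimization of codimension-one Haefliger structures}, J. Differential Geom. \textbf{107} (2017), 157--202. The numbering cited is that of arXiv:0904.2912.

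\bibitem{Stolz} S. Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. (2) \textbf{136} (1992), 511--540.

\bibitem{SuZhang} G. Su and W. Zhang, \emph{Positive scalar curvature on foliations: the noncompact case}, arXiv:1905.12919.

\bibitem{Thurston} W. P. Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. (2) \textbf{104} (1976), 249--268.

\bibitem{Walsh} M. Walsh, \emph{Metrics of positive scalar curvature and generalised Morse functions, Part II}, Trans. Amer. Math. Soc. \textbf{366} (2014), 1--50.

\bibitem{Zhang} W. Zhang, \emph{Positive scalar curvature on foliations}, Ann. of Math. (2) \textbf{185} (2017), 1035--1068.

\end{thebibliography}

\end{document}
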